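# Shortest Tours Visiting $k$ Terminals on Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed $h$, a shortest closed walk through $k$ given terminals in an edge-weighted graph with no $K_h$ minor can be found deterministically in time $2^{O(\sqrt k\log k)}$ times a polynomial. This bound for Subset TSP was known for planar graphs. To our knowledge, no algorithm subexponential in $k$ was known even for planar graphs with one added vertex. Under the Exponential Time Hypothesis, the exponent is optimal up to the factor $\log k$. The proof constructs, without any embedding, a family of cuts along which an optimal tour has small width. The same dynamic program solves Euclidean TSP for $n$ points on $k$ arbitrary lines in time $n^{O(k)}$.

## 1 Introduction

The algorithm of Bellman, Held and Karp [3] finds a shortest closed walk through $k$ terminals of a weighted graph in time $2^k$ times a polynomial. Klein and Marx [13] reduced this to $2^{O(\sqrt k\log k)}$ on planar graphs with small weights. Marx, Pilipczuk and Pilipczuk [20] extended the bound to planar digraphs with arbitrary weights. Many subexponential algorithms for planar graphs have been carried over to all graphs excluding a minor. For this problem, as far as we know, the extension has remained open.

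Here we obtain the extension. Let $G$ be a connected undirected graph with nonnegative integer edge weights $w$, and let $R$ be a set of $k\ge 2$ *terminals*. A *tour* is a closed walk that visits every terminal. It may repeat vertices and edges. Subset TSP asks for an *optimal* tour, that is, one of minimum weight.

**Theorem 1 (Main Theorem).** *For each $h$ there are a constant $c$ and a deterministic algorithm with the following property. Given a $K_h$-minor-free graph with weights in binary and $k$ terminals, it finds an optimal tour in time $2^{c\sqrt k\log k}\cdot L^{O(1)}$, where $L$ is the input length.*

Our approach parallels an idea of de Oliveira Oliveira [9], whose language of slices we adopt. If each path crosses each cut of a vertex ordering few times, then a union of few paths has small width along that ordering, however wide the host graph is. One can then assemble the solution from slices, guessing only their frontiers. A tour is a union of $k$ shortest paths, and the host graph is indeed too wide to help: the shortest paths between terminals can form a grid of side $\Omega(k)$. In [9] the cuts are supplied with the input. Our task is to construct cuts that an optimal tour meets in only $O(\sqrt k)$ vertices.

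## 2 Applications

Unlike planarity, excluding a minor survives the addition of a few vertices. This makes Theorem 1 convenient for reductions.

**Corollary 1.** *On $K_h$-minor-free graphs, the following can be found within the time bound of Theorem 1, with a larger $c$:*

1. *a cheapest family of walks that together visit $k$ terminals, where each walk pays its length and a given nonnegative fee at each of its two ends;*
2. *a shortest closed walk traversing $k$ prescribed edges (Rural Postman).*

Theorem 1 also completes a classification under the Exponential Time Hypothesis (ETH).

**Corollary 2.** *Assume ETH, and let $\mathcal C$ be a class of graphs closed under topological minors. Subset TSP on $\mathcal C$ is solvable in time $2^{o(k)}L^{O(1)}$ if and only if $\mathcal C$ excludes some minor.*

Our dynamic program accepts any family of cuts. With geometric cuts it solves a second classical problem.

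**Theorem 2.** *An optimal Euclidean tour of $n$ points that lie on $k$ arbitrary lines in the plane can be found with $n^{O(k)}$ additions and comparisons of real numbers, given the coordinates and pairwise distances.*

The proofs are in Appendices A and B.

## 3 Overview of the Proof of Theorem 1

In Section 5 we show that two optimal tours, even for different terminal sets, meet only a linear number of times. In Section 6 we show that an optimal tour can be found once we have a family of terminal sets along which it decomposes into narrow slices.

It is tempting to obtain this family from one auxiliary tour, by deleting a few vertices and taking unions of the pieces. This fails when the auxiliary tour passes many times through one vertex. Deleting that vertex leaves up to $k$ pieces, which have exponentially many unions.

In Section 7 we therefore build a *guide*. It consists of optimal tours for at most $k/2$ terminals each, computed in a constant number of rounds. Each round avoids the branch vertices of the earlier rounds. After any set $B$ is deleted from the guide, all but $O(|B|)$ pieces have their terminals cut off from the other terminals in $G-B$ as well. Only unions of the remaining $O(|B|)$ pieces need to be listed. Section 8 combines these facts with a separator theorem.

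## 4 Comparison With Existing Work

The closest work is that of Klein and Marx [13]. They compute a locally optimal tour, show that its union with some optimal tour has treewidth $O(\sqrt k)$, and enumerate unions of intervals of the computed tour. We borrow from them the comparison with a second tour and the exchange inside a grid of crossings. Both [13] and [20] rely on a planar embedding, which orders the edges around a vertex of high degree. The new ingredients here are the guide, its recursive computation, and crossing bounds that need no embedding.

For minor-free graphs, an approximation scheme for Subset TSP is known [16]. Subexponential algorithms are known when the parameter is the number of vertices of the graph or of the solution [10]. Neither result gives Theorem 1.

There are two barriers to improving it. Under ETH, Hamiltonicity of planar graphs has no $2^{o(\sqrt n)}$ algorithm [8], so $\sqrt k$ cannot be replaced by $o(\sqrt k)$. Also under ETH, Steiner Tree with $k$ terminals has no $2^{o(k)}L^{O(1)}$ algorithm even on planar graphs [20]. Hence the proof must use properties special to tours.

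Several tools are standard. Dynamic programming over parities and partitions is in the style of Cook and Seymour [6]. Deriving sparsity from separators and a forbidden biclique follows Fox and Pach [11] and Lee [17]. The reduction to $O(k^4)$ vertices appears in [15].

Theorem 2 was known for parallel or almost parallel lines [7, 21] and for two perpendicular lines [5]. A polynomial algorithm was also known for a fixed set of smooth curves, with an exponent depending on the curves [22]. We know of no earlier bound for arbitrary lines that depends only on their number. Our proof uses Arora's patching [2] and guillotine cuts, which were recently applied to disjoint shortest paths in [19].

## 5 One Optimal Tour versus Another

From now until Section 9, $G$ is a connected $K_h$-minor-free graph on $n$ vertices, and constants in $O(\cdot)$ may depend on $h$. We use two known facts.

**Fact 1 (Mader [4]).** There is an integer $d=d(h)\ge1$ such that every simple $K_h$-minor-free graph on $N$ vertices has at most $dN$ edges.

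An *elimination tree* of a connected graph $\Gamma$ has some vertex $v$ as its root, and elimination trees of the components of $\Gamma-v$ as its subtrees. Every edge of $\Gamma$ joins an ancestor to a descendant.

**Fact 2.** A $K_h$-minor-free graph on $N$ vertices has a set of $O(\sqrt N)$ vertices whose deletion leaves components with at most $2N/3$ vertices each [1]. Applying this recursively, as in [18], gives two consequences.

- (a) For every $t\ge1$, deleting $O(N/\sqrt t)$ suitable vertices leaves components with at most $t$ vertices each.
- (b) If the graph is connected, it has an elimination tree of depth $O(\sqrt N)$.

We assume that the weights are *generic*: they are positive, and distinct sets of edges have distinct weights. This is arranged in Section 8. Shortest paths are then unique in every subgraph.

The *support* of a tour $W$ is the simple graph formed by its vertices and edges. The *nodes* of $W$ are its terminals and the vertices whose degree in the support is not two. If $Z$ contains all nodes, then deleting $Z$ from the support leaves disjoint paths, called the *$Z$-threads* of $W$.

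In an optimal tour, every subwalk with no terminal in its interior is a shortest path. In particular the tour never turns back at a non-terminal, so every thread is a subwalk of the tour.

**Lemma 1.** *An optimal tour $W$ for $k$ terminals has $O(k)$ nodes, and their degrees in the support sum to $O(k)$. Hence, if $Z$ contains the nodes, $W$ has at most $O(k)+|Z\cap V(W)|$ $Z$-threads.*

**Lemma 2.** *For $j=1,2$, let $W_j$ be an optimal tour for some terminal set in a subgraph $G_j$ of $G$. Let $G'$ be a subgraph of both $G_1$ and $G_2$. Let $\mathcal P_j$ be a set of pairwise disjoint paths of $G'$, each of which is a subwalk of $W_j$ containing no terminal of $W_j$. Then:*

1. *the intersection of $e\in\mathcal P_1$ and $f\in\mathcal P_2$ is empty or a path;*
2. *the number of intersecting pairs $(e,f)$ is $O(|\mathcal P_1|+|\mathcal P_2|)$.*

Both lemmas are proved in Appendix C.

## 6 Tours Specified by a Family of Terminal Sets

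This section applies to any weighted graph. Fix a terminal $r$. A *route* is a connected loopless multigraph $F$ with $R\subseteq V(F)\subseteq V(G)$ and all degrees even. An edge $uv$ of $F$ costs $\operatorname{dist}_G(u,v)$. By Euler's theorem, the minimum cost of a route is the weight of an optimal tour.

A *slice* of $F$ is a nonempty set $S$ of its edges. The *frontier* of $S$ consists of $r$ and all vertices incident with both $S$ and $E(F)\setminus S$. The *center* of $S$ is the set of terminals that are incident with $S$ and are not in the frontier.

Let $\mathcal X$ be a family of subsets of $R$ that contains $\emptyset$, and let $z\ge3$. An *$(\mathcal X,z)$-decomposition* of $F$ is a rooted binary tree whose leaves are the edges of $F$, such that the slice below each tree vertex satisfies two conditions:

- its frontier has at most $z$ vertices;
- its center differs from some member of $\mathcal X$ in at most $z$ terminals.

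**Theorem 3.** *If some minimum-cost route has an $(\mathcal X,z)$-decomposition, then an optimal tour can be found from $\mathcal X$ and $z$ with $|\mathcal X|^{O(1)}n^{O(z)}$ operations.*

*Proof.* A *summary* is a tuple $(A,X,O,\Pi)$ in which $r\in A\subseteq V(G)$, $|A|\le z$, the set $X\subseteq R$ differs from a member of $\mathcal X$ in at most $z$ terminals, $O\subseteq A$, and $\Pi$ is a partition of $A$. There are $|\mathcal X|\,n^{O(z)}$ summaries. We derive them by two rules.

*Edge.* For distinct $u,v$, derive $(\{r,u,v\},\emptyset,\{u,v\},\Pi)$ at cost $\operatorname{dist}(u,v)$. Here $\{u,v\}$ is a block of $\Pi$, and so is $\{r\}$ if $r\ne u,v$.

*Gluing.* Take derived summaries $(A_j,X_j,O_j,\Pi_j)$ for $j=1,2$. Let $\Pi^*$ be the finest partition of $A_1\cup A_2$ in which each block of $\Pi_1$ or $\Pi_2$ lies inside a block. Choose $A\subseteq A_1\cup A_2$ that contains $O_1\triangle O_2$ and meets every block of $\Pi^*$. At the sum of the two costs, derive
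$$\bigl(A,\ X_1\cup X_2\cup(R\cap(A_1\cup A_2)\setminus A),\ O_1\triangle O_2,\ \Pi^*|_A\bigr),$$
provided that this is a summary.

By induction, a derivation of $(A,X,O,\Pi)$ yields a multigraph of the same cost with four properties. It contains $A\cup X$. Its vertices of odd degree are exactly $O$. Each block of $\Pi$ lies in one component. Each component meets $A$. In the gluing step we take the union of the two multigraphs and add edge multiplicities; they need not be disjoint. Thus any derivation of the *goal* $(\{r\},R\setminus\{r\},\emptyset,\{\{r\}\})$ yields a route of the same cost.

Conversely, take the assumed decomposition. Summarize each of its slices by its frontier, its center, its vertices of odd degree, and the partition of the frontier by connectivity within the slice. Leaves are derived by the first rule. Two sibling slices share only frontier vertices. Every component of their union meets its frontier, because $F$ is connected and contains $r$. So the second rule derives the summary of the parent. The root has the goal as its summary, and therefore a cheapest derivation of the goal has the optimal cost.

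Since costs are nonnegative, some cheapest derivation repeats no summary along a branch. We find one by relaxing all rules as many times as there are summaries. $\square$

## 7 Guides

Let $k\ge4$, $\rho=2d$ and $Z_0=R$. Write $N(Q)$ for the set of neighbors of $Q$ outside $Q$. For $i=1,\dots,\rho$, perform the following round.

1. Scan the components $Q$ of $G-Z_{i-1}$. *Select* $Q$ if there are distinct $x,y\in N(Q)$ such that no previously selected component of this round is adjacent to both.
2. For each selected $Q$ and each $x\in N(Q)$, choose one edge from $x$ to $Q$. Call it a *port edge*, and call its end in $Q$ a *port*.
3. In each selected $Q$, fix one port. Cover the ports of $Q$ by as few groups as possible, each of size at most $\lfloor k/2\rfloor$, any two sharing exactly the fixed port. For each group, take an optimal tour in $G[Q]$ with that group as its terminal set.
4. Let $K^i$ be the union of $G[Z_{i-1}]$, the port edges, and the supports of these tours. Let $Z_i$ consist of $Z_{i-1}$ and all nodes of these tours.

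The *guide* is $K=K^1\cup\dots\cup K^\rho$. Note that the ports of round $i$ belong to $Z_i$.

**Lemma 3.** *There is a constant $g$ such that the following hold in every round $i$.*

1. *We have $|Z_i|=O(k)$, the groups have total size $O(k)$, and each selected component has at most $g$ groups.*
2. *Let $S\subseteq Z_{i-1}$. If two vertices of $Z_{i-1}\setminus S$ are joined by a path in $G-S$, then they are joined by a path in $K^i-S$.*

*In particular, $K$ is connected.*

*Proof.* (1) Suppose that $|Z_{i-1}|=O(k)$. Each selected component can be contracted to produce the edge $xy$ that caused its selection, and these edges are distinct. By Fact 1, at most $d|Z_{i-1}|$ components are selected. Contracting each of them to one vertex instead shows that there are at most $d(1+d)|Z_{i-1}|$ port edges.

So there are $O(k)$ ports. Each group has room for $\lfloor k/2\rfloor-1\ge k/6$ ports besides the fixed one. Hence each component has $O(1)$ groups, and all groups together have size $O(k)$. Lemma 1 gives $|Z_i|=O(k)$. The number of rounds depends only on $h$, so the constants do too.

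(2) Cut the given path at its vertices in $Z_{i-1}$. A piece with ends $x,y$ is either an edge of $G[Z_{i-1}]$ or has its interior in one component of $G-Z_{i-1}$. In the second case, some selected $Q$ is adjacent to both $x$ and $y$. The tours in $Q$ share a port and together visit all its ports. So $K^i$ contains an $x$–$y$ path with interior in $Q$, and this interior avoids $S$.

Taking $S=\emptyset$ shows that each $K^i$ is connected, and all of them contain $R$. $\square$

Let $B\subseteq V(G)$. Call a component $C$ of $K-B$ *exceptional* if at least one of the following holds:

- (E1) in $K$, it has at least $\rho$ neighbors in $B$;
- (E2) for some $i$, an edge of $K^i$ joins $C$ to a vertex of $B\setminus Z_i$.

Otherwise call $C$ *ordinary*.

**Lemma 4.** *There are $O(|B|)$ exceptional components. If $C$ is ordinary, then every terminal that is joined in $G-B$ to a terminal of $C$ belongs to $C$.*

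*Proof.* Suppose that $m$ components satisfy (E1). Contracting them gives $2dm\le d(m+|B|)$ by Fact 1, so $m\le|B|$. A vertex outside $Z_i$ lies on at most $g$ tours of round $i$ and is a node of none of them. Its degree in $K^i$ is thus at most $2g$. So at most $2g\rho|B|$ components satisfy (E2).

Now let $C$ be ordinary. It has fewer than $\rho$ neighbors in $K$, and the $\rho$ sets $Z_i\setminus Z_{i-1}$ are disjoint. So for some $i$, no such neighbor lies in $Z_i\setminus Z_{i-1}$. Since (E2) fails, every edge of $K^i$ that leaves $C$ ends in $S=B\cap Z_{i-1}$.

Let terminals $x\in C$ and $y$ be joined in $G-B$. Then they are joined in $G-S$, and hence in $K^i-S$ by Lemma 3. A path in $K^i-S$ cannot leave $C$, so $y\in C$. $\square$

List the ordinary components of $K-B$ as $C_1,\dots,C_m$. Let $\mathcal D(B)$ consist of the sets $R\cap C_j$ and the sets
$$R\cap(E\cup C_1\cup\dots\cup C_j),$$
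where $0\le j\le m$ and $E$ is any union of exceptional components. By Lemma 4, $|\mathcal D(B)|\le 2^{O(|B|)}n$. Let $\mathcal D_s$ be the union of the families $\mathcal D(B)$ over all $B$ with $|B|\le s$, and put
$$\mathcal X_s=\{D\cap D' : D,D'\in\mathcal D_s\}.$$
Given the guide, $\mathcal X_s$ can be listed in time $n^{O(s)}$.

## 8 Tours on Graphs Excluding a Given Minor

Let $W$ be an optimal tour for $R$, and let $U$ be the union of its support with $K$. Let $Z$ consist of $Z_\rho$ and the nodes of $W$.

Define a graph $\Gamma$ whose vertices are $Z$ and the vertices of degree at least three in $U$. All other vertices of $U$ have degree two. Two distinct vertices are adjacent in $\Gamma$ if $U$ has a path between them with no interior vertex in $V(\Gamma)$. Then $\Gamma$ is a connected minor of $G$. It is used only in the analysis.

**Lemma 5.** *$\Gamma$ has $O(k)$ vertices.*

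*Proof.* By Lemmas 1 and 3, $|Z|=O(k)$. Arrange the tours in $O(1)$ *layers*. One layer is $W$ alone. For each round $i$ and each $j\le g$, one layer consists of the $j$-th tour of every selected component that has one. The tours in a layer are vertex-disjoint, so by Lemmas 1 and 3 each layer has $O(k)$ $Z$-threads.

Fix two layers and a component $G'$ of $G-Z$. For each $i$, the graph $G'$ lies within one component of $G-Z_{i-1}$. Hence the threads of a layer that lie in $G'$ all come from one tour, and that tour is optimal in a graph containing $G'$. Lemma 2 therefore applies in $G'$. Summing over all $G'$ and all pairs of layers gives $O(k)$ intersecting pairs of threads, each intersecting in a path.

Let $v\notin Z$ have degree at least three in $U$. All edges of $U$ at $v$ belong to tours. If $v$ is not an end of a thread, then two threads use different pairs of edges at $v$, so $v$ is an end of their intersection. There are thus $O(k)$ such vertices. $\square$

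**Theorem 4.** *There is $s=O(\sqrt k)$, depending only on $h$ and $k$, such that some minimum-cost route has an $(\mathcal X_s,s+3)$-decomposition.*

*Proof.* Cut $W$ at every visit to $V(\Gamma)$. Each piece has no interior terminal, so it is a shortest path, and its ends are adjacent in $\Gamma$. Replacing each piece by an edge gives a minimum-cost route $F$.

*Claim. If $B\subseteq V(\Gamma)$ and $Y$ is a component of $\Gamma-B$, then $R\cap Y$ is either the terminal set of one ordinary component of $K-B$, or the terminal set of a union of exceptional components.*

Terminals in one component of $K-B$ lie in one component of $\Gamma-B$. So $R\cap Y$ is the terminal set of a union of components of $K-B$. All terminals of $Y$ are joined in $G-B$. If one of them lies in an ordinary component $C$, Lemma 4 gives $R\cap Y=R\cap C$. This proves the claim.

By Lemma 5 and Fact 2(b), $\Gamma$ has an elimination tree whose branches have at most $s=O(\sqrt k)$ vertices. For a vertex $v$, let $B_v$ consist of $v$ and its ancestors, and let $Y_v$ consist of $v$ and its descendants. Then $Y_v$ is a component of $\Gamma-(B_v\setminus\{v\})$. By the claim, $R\cap Y_v\in\mathcal D_s$.

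For each child $u$ of $v$, the set $Y_u$ is a component of $\Gamma-B_v$. Order the children as follows. First come those whose terminals, if any, lie in exceptional components of $K-B_v$. Then come those with $R\cap Y_u=R\cap C_j$, by increasing $j$.

Let $Y'$ be the union of the sets $Y_u$ over an initial segment of this order. We show that $R\cap Y'\in\mathcal X_s$. If the segment contains only children of the first kind, then $R\cap Y'\in\mathcal D(B_v)$. Otherwise, suppose it ends with the child corresponding to $C_j$, and let $E$ be the union of all exceptional components. Then
$$R\cap Y'=(R\cap Y_v)\cap\bigl(R\cap(E\cup C_1\cup\dots\cup C_j)\bigr)\in\mathcal X_s .$$

Assign each edge of $F$ to its lower end in the elimination tree. The edges assigned to $Y_v$ are exactly the edges with an end in $Y_v$. Build a binary tree for this set recursively: glue the trees of the children one at a time in the above order, skipping empty ones, and then glue the edges assigned to $v$ one at a time.

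Consider a slice formed by these gluings at $v$. For some $Y'$ as above, it contains all edges incident with $Y'$, and its edges have both ends in $Y'\cup B_v$. Its frontier is therefore contained in $B_v\cup\{r\}$. Its center differs from $R\cap Y'$ only within $B_v\cup\{r\}$. Finally, a single edge has an empty center and at most three frontier vertices. So all slices satisfy both conditions. $\square$

**Proof of Theorem 1.** First suppose that the weights are generic. For $k\le3$, join the terminals by shortest paths. For $k\ge4$, build the guide, finding its tours by recursive calls on the graphs $G[Q]$. Then list $\mathcal X_s$ and apply Theorem 3. The output is optimal by Theorem 4.

There are $O(k)$ recursive calls, each with at most $\lfloor k/2\rfloor$ terminals. So the number of operations satisfies
$$\tau(k)\le O(k)\cdot\tau(\lfloor k/2\rfloor)+n^{O(\sqrt k)}.$$
Since $k^{O(\log k)}\le n^{O(\sqrt k)}$, we obtain $\tau(k)=n^{O(\sqrt k)}$.

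For arbitrary weights, number the edges $e_0,\dots,e_{m-1}$ and replace $w(e_j)$ by $2^{m+2}w(e_j)+2^j$. The new weights are generic. Some optimal tour for the old weights uses each edge at most twice, so its added terms sum to less than $2^{m+1}$. Hence every tour that is optimal for the new weights is optimal for the old ones.

It remains to reduce $n$. Keep only the shortest paths between pairs of terminals, which preserves the optimum. Any two of these paths meet in a path or not at all. Every non-terminal of degree at least three is an end of such an intersection, so there are $O(k^4)$ of them. Suppress the non-terminals of degree two, adding up edge weights. The result is a minor of $G$ with generic weights and $O(k^4)$ vertices. On this graph the algorithm performs $2^{O(\sqrt k\log k)}$ operations on numbers of polynomial length. $\square$

## 9 Final Comments

The principle, also seen in [9], that the width of the solution matters more than the width of the host graph, remains useful when no suitable cuts are supplied. For tours on minor-free graphs, the cuts can be read off from optimal tours of smaller instances.

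We have not removed the factor $\log k$, and we do not know how to do so even for planar graphs. We also leave open the directed problem on minor-free graphs, because Lemma 2 reverses part of a tour.

## A Proof of Theorem 2

Let $F$ be an optimal tour, drawn with straight edges and given an orientation. We first show that its length inside any closed axis-parallel square $Q$ of side $\ell$ is at most $(3k+6)\ell$.

Assume that $F$ meets $Q$. Delete the part of $F$ in $Q$ and add three things:

- the boundary of $Q$, of length $4\ell$;
- two copies of the intersection of each line with $Q$, of total length at most $3k\ell$;
- boundary arcs that pair up consecutive ends of the remaining pieces of $F$. The shorter of the two alternating pairings has length at most $2\ell$.

The result is connected, has even degrees, and passes through every point. Shortcutting an Euler tour of it gives a tour, so the bound follows from the optimality of $F$.

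Start with a square that contains $F$ in its interior. Split each rectangle containing at least two points by a segment perpendicular to a longest side, placed in the middle third of that side. If that side has length $\ell$, the rectangle lies in a square of side $\ell$. A uniformly random such cut therefore meets at most $(3k+6)\ell/(\ell/3)=9k+18$ edges in expectation. Choose a cut that meets at most this many edges and contains no input point. The diameters of the rectangles tend to zero, so the process ends.

For each nonempty rectangle, take the slice of edges whose tails lie in it. These slices form a binary tree once repeated slices are merged. Apart from $r$, every frontier vertex is the head of an edge with exactly one end in the rectangle. Such an edge meets one of the at most four cuts that contain the sides of the rectangle. So the frontier has at most $z=4(9k+18)+1$ vertices. The center is the set of points in the rectangle that are not in the frontier.

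Thus $F$ has an $(\mathcal X,z)$-decomposition, where $\mathcal X$ consists of the $O(n^4)$ point sets cut out by axis-parallel rectangles. Apply Theorem 3 to the complete graph on the points. $\square$

## B Proofs of Statements from Section 2

**Proof of Corollary 1.** (1) Add a new terminal and join it to every vertex $v$ by an edge whose weight is the fee at $v$. The new graph has no $K_{h+1}$ minor. Cutting a tour at the new terminal gives a family of walks of the same cost, and conversely.

(2) We may assume $h\ge4$. For each prescribed edge $uv$, keep $uv$ and add a path $u\,a\,b\,v$ whose three edges have weight $M=2w(E(G))+1$. This creates no $K_h$ minor. The terminals are all new vertices and one end of one prescribed edge.

A tour uses the three edges of an added path with multiplicities of equal parity. It therefore pays at least $3M$ on that path, and at least $4M$ unless it uses each edge exactly once. Some tour pays exactly $3M$ on every added path and less than $M$ elsewhere: double all edges of $G$, and replace one copy of each prescribed edge by its path.

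Hence optimal tours traverse every added path exactly once. Such tours correspond to closed walks of $G$ that traverse all prescribed edges, with weights differing by a fixed constant. $\square$

**Proof of Corollary 2.** One direction is Theorem 1. Suppose that $\mathcal C$ excludes no minor. A minor of maximum degree three is also a topological minor, so $\mathcal C$ contains all graphs of maximum degree three. Under ETH, Hamiltonicity of these graphs has no $2^{o(n)}$ algorithm, by sparsification [12] and the standard linear-size reductions. Hamiltonicity is the special case of Subset TSP with unit weights and $R=V(G)$. $\square$

## C Proofs of Results from Section 5

**Proof of Lemma 1.** The case $k=1$ is trivial. Otherwise, take the multigraph of edges of $W$, with their multiplicities, and suppress all non-terminals of degree two. Call the result $M$. Each edge of $M$ represents a shortest path of $G$, and each non-terminal has degree at least four in $M$.

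Let $S$ be a subtree of $M$ that contains all terminals and has as few vertices as possible. Let $J=M-E(S)$. Then $J$ is a forest, and in particular has no parallel edges. Indeed, deleting a cycle of $J$ would keep all degrees even and all terminals connected, giving a shorter tour.

Call a vertex *key* if it is a terminal or has degree at least three in $S$. The leaves of $S$ are terminals, so there are at most $2k$ key vertices. A leaf of $J$ has odd degree in $S$ and is therefore key.

Let $Z^*$ consist of the key vertices and the vertices of degree at least three in $J$. In a forest with $p$ leaves, the vertices of degree at least three have degree sum at most $3p$. So $Z^*$ has $O(k)$ vertices, with degree sum $O(k)$ in $M$. Every other vertex of $M$ has degree exactly two in both $S$ and $J$.

Suppose that $x\notin Z^*$ has no neighbor in $Z^*$, and let $xy$ be an edge of $J$. Then $y\in V(S)$. Let $x'$ follow $x$ on the $x$–$y$ path of $S$. If $x'\ne y$, then $S-x'+xy$ is a smaller tree containing all terminals, since $x'$ is not key. This is a contradiction.

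So both edges of $J$ at $x$ are parallel to edges of $S$. Parallel edges of $M$ represent the same path of $G$, because shortest paths are unique. Hence $x$ has degree two in the support, as do all suppressed vertices.

Every node therefore lies in $Z^*$ or is one of its $O(k)$ other neighbors in $M$, each of which has degree four in $M$. This proves the first statement. Deleting the nodes leaves $O(k)$ paths, and each further deleted vertex adds at most one. $\square$

**Proof of Lemma 2.** Each path in $\mathcal P_j$ is a shortest path of $G_j$, and hence of $G'$. If two of the paths share vertices $x$ and $y$, both contain the unique shortest $x$–$y$ path of $G'$. This proves (1).

Orient each path by one of its traversals in its tour. We claim that there are no three paths of $\mathcal P_1$ that all meet the same seven paths of $\mathcal P_2$.

Suppose otherwise, and choose a vertex in each of the 21 intersections. These vertices are distinct. Three vertices have six orders, so two of the seven paths, $f$ and $f'$, meet the three paths in the same order at the chosen vertices. Among the three paths, two, $e$ and $e'$, meet $f$ and $f'$ in the same order. Name the chosen vertices
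$$x\in e\cap f,\qquad y\in e\cap f',\qquad x'\in e'\cap f,\qquad y'\in e'\cap f',$$
exchanging $f$ and $f'$ if necessary so that $x$ precedes $y$ on $e$.

The tour $W_1$ has the form $e[x,y]\cdot\beta\cdot e'[x',y']\cdot\gamma$. Follow $f$ from $x$ to $x'$, then $\beta$ backwards to $y$, then $f'$ to $y'$, and then $\gamma$. This is a closed walk in $G_1$ that visits all terminals of $W_1$. By optimality,
$$w(e[x,y])+w(e'[x',y'])\le w(f[x,x'])+w(f'[y,y']).$$
Since $f$ and $f'$ meet $e$ and $e'$ in the same order, the same exchange applies to $W_2$ and gives the reverse inequality.

By genericity, $e[x,y]\cup e'[x',y']$ and $f[x,x']\cup f'[y,y']$ have the same edges. But $x$ and $y$ lie in one component of the first graph and in different components of the second. This proves the claim.

By the claim and the Kővári–Sós–Turán theorem [14], any $q$ of the paths have at most $c_0q^{5/3}$ intersecting pairs, for an absolute constant $c_0\ge1$.

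Let $p=|\mathcal P_1|+|\mathcal P_2|$, and let $N$ be the number of intersecting pairs. Their intersections are pairwise disjoint paths. Form a graph $\Lambda$ on these $N$ intersections by joining two of them if they are consecutive along one of the $p$ paths. Then $\Lambda$ is a minor of $G$. By Fact 2(a), it has a set $T$ of at most $c_1N/\sqrt t$ vertices whose deletion leaves components of size at most $t$.

Each intersection lies on two paths. So deleting $T$ splits the sequences of intersections along the paths into at most $p+2|T|$ nonempty runs. Each run lies in one component of $\Lambda-T$. A component with $m\le t$ vertices and $q$ runs involves at most $q$ paths. Hence $m\le c_0q^{5/3}$, which gives $q\ge m/(c_0t^{2/5})$. Summing over the components,
$$p+2|T|\ \ge\ \frac{N-|T|}{c_0t^{2/5}}.$$
Since $2/5<1/2$, we can choose $t$, depending only on $h$, so that $|T|\le N/(8c_0t^{2/5})$. Then $p\ge N/(2c_0t^{2/5})$, which proves (2). $\square$
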